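\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Cycl}{\operatorname{Cycl}}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\g}{\mathfrak g}
\newcommand{\e}{\mathfrak e}
\newcommand{\z}{\mathfrak z}
\newcommand{\q}{\mathfrak q}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Finite cyclicity of open period annuli\\ of analytic vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Pi$ be a relatively compact open period annulus of an analytic vector field on a surface. We prove that $\Pi$ has finite cyclicity under every multi-parameter analytic deformation, and that this cyclicity is attained along an analytic arc of parameters. Nothing is assumed about the singular points on the boundary of $\Pi$. This removes the finiteness hypothesis from a theorem of Gavrilov and answers a question of Gavrilov and Novikov.
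\end{abstract}

\section{Statement of the result}

Consider an analytic family $X_\lambda$, $\lambda\in(\R^q,0)$, of vector fields on a real analytic surface, and an open period annulus $\Pi$ of $X_0$. Thus $\Pi$ is bi-analytic to $S^1\times(0,1)$, and the circles $S^1\times\{u\}$ are periodic orbits. The cyclicity $\Cycl(\Pi,X_\lambda)$ counts the limit cycles which can converge to a compact part of $\Pi$ as $\lambda\to0$ (Definition \ref{cycl}).

Let $d(u,\lambda)=\sum_I d_I(u)\lambda^I$ be the displacement function on a cross-section of $\Pi$. Along an analytic arc $\xi:\varepsilon\mapsto\lambda(\varepsilon)$, $\lambda(0)=0$, either $d$ vanishes identically or
$$
d(u,\lambda(\varepsilon))=\varepsilon^k\bigl(M_\xi(u)+O(\varepsilon)\bigr),\qquad M_\xi\not\equiv0 .
$$
Denote by $\mathcal Z(M_\xi)$ the number of zeros of the Melnikov function $M_\xi$ on $(0,1)$, with multiplicities. In the first case we take this number to be $0$. Our main result is the following.

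\begin{theorem}\label{main}
If the closure of $\Pi$ is compact, then
$$
\Cycl(\Pi,X_\lambda)\le\sup_\xi\mathcal Z(M_\xi)<\infty ,
$$
and there is an analytic arc $\varepsilon\mapsto\lambda(\varepsilon)$, $\lambda(0)=0$, such that
\begin{equation}\label{arc}
\Cycl(\Pi,X_\lambda)=\Cycl(\Pi,X_{\lambda(\varepsilon)}).
\end{equation}
\end{theorem}

Gavrilov \cite{G} proved (\ref{arc}) under the assumption that the cyclicity is finite, and observed that this assumption is a case of Roussarie's conjecture \cite[p.~23]{R}. Gavrilov and Novikov \cite{GN} established finiteness when $X_0$ is Hamiltonian, and when all its singular points near $\overline\Pi$ are orbitally linearizable saddles. They left the general case as an open question. For polynomial families, finiteness also follows from the uniform bound on limit cycles in the recent manuscript \cite{O}. That bound depends on the degree and does not apply to analytic families. In Theorem \ref{main} the boundary of $\Pi$ may contain non-linearizable saddles, saddle-nodes, degenerate points and curves of zeros.

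We deduce Theorem \ref{main} from a non-oscillation property.

\begin{theorem}\label{nonosc}
Suppose that $\overline\Pi$ is compact. Each end of $\Pi$ has a cross-section, with a parameter $u\in(0,u_0)$ tending to $0$ at that end, on which the following holds. Every real polynomial in the functions $d_I$ and their derivatives either vanishes identically or has no zeros near $u=0$.
\end{theorem}

\noindent\textbf{Example.} Both conclusions of Theorem \ref{main} fail without compactness. Let $g(u)=(2+\sin u)/(1+u^2)$, $\Pi=\R^2\setminus\{0\}$ and
$$
X_\lambda=-y\partial_x+x\partial_y+\bigl(\lambda_1g(x^2+y^2)-\lambda_2\bigr)(x\partial_x+y\partial_y).
$$
The limit cycles are the circles on which $g=\lambda_2/\lambda_1$. The number of positive solutions of $g=c$ is finite for each $c$, but unbounded as $c\to0^+$. So the cyclicity is infinite, although it is finite along each arc. In particular it does not suffice to show that each $\mathcal Z(M_\xi)$ is finite. This is why Theorem \ref{nonosc} is stated so as to include Wronskians.
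\medskip

Theorem \ref{nonosc} concerns compositions of transition maps at saddles and saddle-nodes, the subject of Dulac's problem \cite{E,I}; see also \cite{Y}. We do not use the finiteness theorems of these works or of \cite{O}, but we borrow several ideas. Functional cochains and the Phragm\'en--Lindel\"of principle were brought to the subject by Ilyashenko \cite{I}. Hardy fields containing the transition maps of hyperbolic saddles were built in \cite{S,GKS}. Raising exponential smallness from one scale to the next is the idea of the relative Watson lemma \cite{MaR} and of accelero-summation \cite{E}, and our towers are an analytic version of transbases \cite{H}. The closest method is the separation theorem of \cite{O}, which uses ordered logarithmic scales, smoothly interpolated lateral determinations and nested complex bands, in several variables. We give a self-contained one-variable argument of this kind.

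Section \ref{digression} collects preliminary facts. The proofs are in Section \ref{proof}. Section \ref{remarks} contains an application to period functions and describes what remains open.

\section{Digression}\label{digression}

Asymptotic estimates are meant for large values of the variable, and $\delta,C$ are positive constants which may change from line to line. We write $F=O^\infty(\phi)$ if $F$ and each of its partial derivatives are $O(\phi)$.

\subsection{Cyclicity and the Bautin ideal}\label{bautin}

\begin{definition}\label{cycl}
The cyclicity of a compact invariant set $K\subset\Pi$ is the least $N$ such that some neighborhood of $K$ contains at most $N$ limit cycles of $X_\lambda$ for all small $\lambda$. Its supremum over $K$ is $\Cycl(\Pi,X_\lambda)$.
\end{definition}

The Taylor coefficients of $d(\cdot,\lambda)$ at a point of $(0,1)$ generate the Bautin ideal $(\varphi_1,\dots,\varphi_p)$. For each $[a,b]\subset(0,1)$ we have $d=\sum\varphi_i(\lambda)h_i(u,\lambda)$ near $[a,b]\times\{0\}$, with analytic $h_i$ \cite{R}. The order of $d$ along an arc is the least order of the $\varphi_i$, so $M_\xi$ is a linear combination of the $h_i(u,0)$. Hence the Melnikov functions span a finite-dimensional space $V$.

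Each $M_\xi$ is also a finite linear combination of the $d_I$. A change of cross-section conjugates the return maps. It therefore changes all the $M_\xi$ by the same reparameterization and the same nowhere vanishing factor.

The next statement is essentially the theorem of \cite{G}.

\begin{proposition}\label{select}
For each integer $N$ with $1\le N\le\Cycl(\Pi,X_\lambda)$ there is an arc $\xi$ such that $N\le\Cycl(\Pi,X_{\lambda(\varepsilon)})\le\mathcal Z(M_\xi)$.
\end{proposition}

\begin{proof}
For some $[a,b]\subset(0,1)$, the semi-analytic set
$$
\Bigl\{(u_1,\dots,u_N,\lambda):\ a\le u_1<\dots<u_N\le b,\ \ d(u_i,\lambda)=0,\ \ \sum\varphi_i(\lambda)^2>0\Bigr\}
$$
has a limit point with $\lambda=0$. The curve selection lemma gives an analytic arc which starts at that point and enters the set. Along it $X_{\lambda(\varepsilon)}$ has at least $N$ limit cycles. The second inequality follows from Hurwitz's theorem.
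\end{proof}

\subsection{The ends of a period annulus}\label{ends}

Let $\overline\Pi$ be compact. We use the real form of Seidenberg's desingularization theorem, adapted to a divisor \cite{Se,CCD}. After finitely many blow-ups at points lying over zeros of $X_0$, the following holds near $\overline\Pi$.
\begin{itemize}
\item The exceptional curves and the curves of zeros of $X_0$ form a normal crossing divisor $\mathcal D$, disjoint from $\Pi$.
\item Locally $X_0$ is an analytic field $Y$ times powers of the equations of the branches of $\mathcal D$. The zeros of $Y$ are isolated, with real eigenvalues which are not both zero. (Non-real eigenvalues are removed by one more blow-up.)
\item Each branch of $\mathcal D$ is either invariant or everywhere transversal to $Y$.
\end{itemize}
If $\ell$ is a local equation of $\mathcal D$, then $X_\lambda$ is proportional to
\begin{equation}\label{pert}
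Y+\ell^{-m}Y_1(\cdot,\lambda),\qquad Y_1\text{ analytic},\quad Y_1(\cdot,0)=0 .
\end{equation}

Let $\Gamma$ be the limit set of the orbits of $\Pi$ at one end. It contains a regular point of $Y$, since small neighborhoods of the zeros of $Y$ contain no closed orbits. It meets no transversal branch of $\mathcal D$, since the orbits of $\Pi$ would cross such a branch.

A compact transversal meets $\Pi$ in finitely many intervals. Indeed, all of them except possibly the two extreme ones cross the orbit $u=1/2$. Thus the transversal meets $\Gamma$ in finitely many points, and a leaf in $\Gamma$ is either closed or tends to zeros of $Y$ in both directions. At such a zero the adjacent orbits of $\Pi$, being closed, pass through a hyperbolic sector. There are finitely many such sectors.

Consequently, on a half-transversal to $\Gamma$, the return map is a composition of finitely many \emph{passages}
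$$
Q(x,\lambda)=\sum_IQ_I(x)\lambda^I .
$$
Each passage follows a compact arc of a leaf, or crosses a hyperbolic sector of a saddle or of a semi-hyperbolic point (which we call a saddle-node). The coordinates on the transversals are analytic, vanish on $\Gamma$, and are positive on the side of $\Pi$.

\subsection{A Phragm\'en--Lindel\"of estimate}\label{PLsec}

Let $D=\{t=r+iv:\ r\ge r_0,\ -a(r)\le v\le b(r)\}$, where $a,b$ are bounded positive $C^1$ functions such that
\begin{equation}\label{strip}
\tfrac12\le a/b\le2,\qquad a',b'\to0,\qquad\int^\infty\frac{a'^2+b'^2}{a+b}\,dr<\infty .
\end{equation}
Put $\omega(r)=\exp\int^r\pi/(a+b)$. By Warschawski's theorem \cite{W} there is a univalent function $W$ on $D$, with $\re W>0$ inside and $\re W=0$ on the two long sides, such that uniformly
$$
\log W(r+iv)=\log\omega(r)+i\pi\,\frac{v+(a-b)/2}{a+b}+o(1).
$$
For large $r_0$ we thus have $|W|\le2\omega$ on $D$. On the real axis, $|\arg W|\le\pi/4$ and $\re W\ge\omega/2$.

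\begin{lemma}\label{PL}
Let $F=O^\infty(1)$ on $D$, and let $F(r)=O(e^{-N\omega(r)})$ on the real axis for every $N$. If $F$ is holomorphic, then $F=0$. If $\bar\partial F=O^\infty(e^{-3\nu(r)})$, where $\nu/\omega$ is nondecreasing and $\nu/r\to+\infty$, then
$$
F(r)=O(e^{-\nu(\tilde r)}),\qquad\text{where }\ \omega(\tilde r)=\omega(r)/8 .
$$
\end{lemma}

\begin{proof}
We may assume $|F|\le1$. The Laplacian of $\log|F|$ is $4\re\partial(\bar\partial F/F)$, which is $O(e^{-\nu})$ on the set $\{|F|>e^{-\nu}\}$. For large $r_0$ the function $\log|F|+e^{-r}$ is therefore subharmonic on that set.

Fix $\tilde r\ge r_0$ and put $N=\nu(\tilde r)/(2\omega(\tilde r))$. Then $N\re W\le\nu(\tilde r)$ for $r\le\tilde r$, and $N\re W\le\nu(r)$ for $r\ge\tilde r$. Let
$$
U=\max\bigl(\log|F|+e^{-r}-1+N\re W-\nu(\tilde r),\ 0\bigr).
$$
Where $U>0$ we have $|F|>e^{-\nu}$, so $U$ is subharmonic. It is $O(|W|)$, and it vanishes on $\partial D$ and far out on the real axis. Each of the two halves of $D$ is mapped by $W$, up to a bounded part, into a sector of opening $3\pi/4$. By the Phragm\'en--Lindel\"of principle $U$ is bounded on each half. Hence $U=0$. At the real point where $\omega(r)=8\omega(\tilde r)$ we have $N\re W\ge2\nu(\tilde r)$, and so $\log|F(r)|\le1-\nu(\tilde r)$.

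If $F$ is holomorphic, this argument applies to $\nu=A\omega$ for every $A>0$, with the same $r_0$. Thus $F=0$.
\end{proof}

\subsection{Dulac functions and lateral functions}

For small $\gamma>0$ let $\Omega_\gamma=\{z:\ |z|\ge1/\gamma,\ \re z\ge|z|^{1-\gamma}\}$.

\begin{definition}
A \emph{Dulac function} is a holomorphic function on some $\Omega_\gamma$ which, for every $N$, differs by $O(e^{-N\re z})$ from a finite sum $\sum P_\alpha(z)e^{-\alpha z}$, with real $\alpha$ and polynomial $P_\alpha$.

A \emph{lateral function} is a holomorphic function $h$ on some set
$$
\Omega_\gamma\cup\{|z|\ge1/\gamma,\ 0\le\arg z\le3\pi/4+\gamma\},
$$
having there an asymptotic Laurent series in $z^{-1/k}$ for some $k$, with the following property. On the part $|z|\ge1/\gamma$ of the Riemann surface of $\log z$ there is a smooth function $h^\sharp$, equal to $h$ in a sector around $\arg z=0$, such that $\bar\partial h^\sharp=O^\infty(e^{-\delta|z|})$ and $h^\sharp$ has the same asymptotic series, uniformly in $\arg z$ and with all derivatives.
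\end{definition}

Both classes are closed under differentiation, after decreasing $\gamma$. We take $\partial h^\sharp$ for $(h')^\sharp$.

Lateral functions will come from the classical theory of Abel's equation. Fix $k$, put $x=z^{-1/k}$, and consider the petals
$$
P_l=\{|z|\ge1/\gamma,\ |\arg z-(l+\tfrac12)\pi|\le\pi-|z|^{-\gamma}\},\qquad l\in\mathbb Z .
$$
A \emph{cochain} is a family of holomorphic functions $h_l$ on $P_l$, depending only on $l\bmod 2k$ as functions of $x$, which have a common asymptotic Laurent series in $x$ and satisfy
\begin{equation}\label{jump}
h_l-h_{l-1}=O(e^{-\delta|z|})\qquad\text{for }|\arg z-l\pi|\le\gamma .
\end{equation}
The component $h_0$ is a lateral function. To obtain $h^\sharp$, glue $h_{l-1}$ to $h_l$ by a cut-off function of $\arg z$ in the sector $-\gamma/2<\arg z-l\pi<-\gamma/4$.

Let $T$ be a germ, holomorphic in $x$, which acts as $z\mapsto z+2\pi i+O(x)$. Put $\Delta h=h\circ T-h$. Cochains, with $\gamma$ and $\delta$ allowed to vary, form a differential ring $\mathcal C$ containing the convergent Laurent series. It is closed under composition with $T$, under substitution of elements tending to $0$ in convergent series, and under inversion of maps $z\mapsto z(1+h)$ with $h=O(x)$. These operations are performed on each petal after decreasing $\gamma$. This is possible because the maps in question change $\arg z$ by $O(|z|^{-1/k})$.

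\begin{lemma}\label{abel}
For $R\in\mathcal C$ the equation $\Delta h=R$ has a solution in $\mathcal C+\C\log z$. For $R\in\mathcal C[\log z]$ it has a solution in $\mathcal C[\log z]$.
\end{lemma}

\begin{proof}
Let $R\in\mathcal C$. Since $\Delta x^p\sim-(2\pi ip/k)x^{p+k}$ for $p\ne0$ and $\Delta\log z\sim2\pi i x^k$, there is a unique formal solution without constant term. Subtracting a truncation of it, we may assume $R=O(z^{-N})$ with $N$ large. Put
$$
h_l=-\sum_{n\ge0}R_l\circ T^n\quad(l\text{ even}),\qquad h_l=\sum_{n\ge1}R_l\circ T^{-n}\quad(l\text{ odd}).
$$
During the first $O(|z|)$ steps, the orbit of $z$ deviates from a vertical line by $O(|z|^{1-1/k}\log|z|)$. After that it runs near the bisector of the petal. If $z$ lies in a petal with a sufficiently small parameter $\gamma'$, the orbit thus stays in $P_l$, and its $n$th point has modulus at least $\delta(|z|^{1-\gamma'}+|n-n_0|)$ for some $n_0$. Hence $h_l=O(|z|^{(1-\gamma')(1-N)})$. The resulting solution does not depend on $N$, because a $T$-invariant function tending to $0$ along these orbits is zero. So it has the formal solution as its asymptotic series.

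We check (\ref{jump}) for $\chi=h_l-h_{l-1}$. The case $R=2\pi i$ provides a coordinate $w\sim\pm z$ on the sector in which $T$ is a translation by $\pm2\pi i$ and $\arg w$ is small. There $\chi\to0$ and $\chi(w+2\pi i)-\chi(w)=O(e^{-\delta|w|})$, with $\delta<1$. The integrals $c_p(r)=\int_r^{r+2\pi i}\chi(w)e^{pw}dw$ satisfy $c_p'=O(e^{(p-\delta)r})$ uniformly in $p\in\mathbb Z$. Integrate from $+\infty$ if $p\le0$, and from a fixed point if $p\ge1$. We find that the Fourier coefficients $e^{-pr}c_p(r)$ have $\ell^2$ norm $O(e^{-\delta r})$. By Parseval's identity and the mean value inequality, $\chi$ is exponentially small on the line $\im w=\pi$. By the two-constants theorem it is so in a narrower sector.

Finally, let $R$ have leading term $R_p\log^pz$, and solve $\Delta(h+c\log z)=R_p$. Subtracting $\Delta\bigl(h\log^pz+c\log^{p+1}z/(p+1)\bigr)$ from $R$ lowers its degree in $\log z$.
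\end{proof}

\section{Proof}\label{proof}

We construct rings of germs at $+\infty$, show that their nonzero elements have leading terms, and then place the functions $d_I$ in one of these rings.

\subsection{Towers}

We use complex-valued germs at $t=+\infty$. We write $f\prec g$ if $f/g\to0$, $f\preceq g$ if $f=O(g)$, and $f\asymp g$ if $f\preceq g\preceq f$. Consider \emph{scales}
$$
t=Z_1\prec Z_2\prec\dots\prec Z_n,\qquad\re Z_j\to+\infty,\quad\im Z_j\to0 .
$$
A \emph{monomial} is a germ $\m=\exp\sum c_jZ_j$ with real $c_j$. Its \emph{level} is the largest $j$ with $c_j\neq0$, and it is \emph{large} if this $c_j$ is positive. Monomials are totally ordered by $\prec$. Fix a finite set $\mathcal E$ of large monomials of level at least $2$.

\begin{definition}
Put $K_0=\C$. Let $K_j$ be the smallest ring of germs which contains $K_{j-1}$ and all $e^{cZ_j}$, $c\in\R$, and is closed under the following operations.
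\begin{itemize}
\item[(A)] Forming $A(s_1,\dots,s_p)$, where $A$ is a convergent power series and the $s_i\in K_j$ tend to $0$.
\item[(D)] Forming $\phi(\zeta)$, where $\phi$ is a Dulac function and $\zeta=\sum_{i=2}^mc_iZ_i+c+s$. Here $2\le m\le j$, the $c_i$ are real, $c_m>0$, $c\in\C$, and $s\in K_j$ tends to $0$.
\item[(L)] Forming $h(E)$, where $h$ is a lateral function, $E\in K_j$ has bounded imaginary part, and $E\sim c\e$ with $c>0$ and $\e\in\mathcal E$ of level at most $j$.
\end{itemize}
These data form a \emph{tower} if $Z_j\in K_{j-1}$ for $2\le j\le n$.
\end{definition}

The scales and the arguments in (L) need not be real. This allows us to use a single lateral sum on a Stokes line.

\begin{theorem}\label{tower}
In any tower, every nonzero $f\in K_n$ satisfies $f\sim c\m$ for some $c\in\C^*$ and some monomial $\m$.
\end{theorem}

The proof is by induction on $n$. The elements of $K_1$ are absolutely convergent series $\sum a_\alpha e^{-\alpha t}$ whose exponents tend to $+\infty$, so the case $n=1$ is clear. In the next two subsections $n\ge2$, and the theorem is assumed for $K_{n-1}$. In particular $Z_j\sim c\z_j$ for $2\le j\le n$, where $c>0$ and $\z_j$ is a large monomial of level less than $j$.

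\subsection{Extension to complex strips}

We extend the germs of $K_n$ to a set $D$, which is either a real half-line or one of the strips defined below. The half-line is to be treated first. For a monomial put $\rho_\m(r)=\frac d{dr}\log|\m(r)|$. On the half-line Lemma \ref{scales} will give, for large $\m$,
\begin{equation}\label{rate}
\rho_\m\ge\delta,\qquad r^2\rho_\m=O(\log^4|\m|).
\end{equation}
In particular, $\m\prec\n$ implies $\rho_\n-\rho_\m\ge\delta$.

A \emph{gauge} is a monomial $\g\succeq\z_n$. Put $\rho=\rho_\g$. Choose $\theta>0$ so small that $4\theta\le\rho$, and that $\rho_\m\le\rho-2\theta$ for all $\m\prec\g$ in $\mathcal E\cup\{\z_2,\dots,\z_n\}$. The strip $D_\g$ is given by $r\ge r_0$, $-a\le v\le b$, where
$$
a=\frac{\pi}{2(\rho+r^{-2})},\qquad
b=a\ \text{ if }\g=\z_n,\qquad b=\frac\pi{2(\rho-\theta)}\ \text{ if }\g\succ\z_n .
$$
We increase $r_0$ whenever necessary. Let $\g^+$ be the least element of $\mathcal E$ with $\g^+\succ\g$, if there is one.

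We define sets $R_j$ of smooth functions on $D$ inductively, starting from $R_0=\C$. An element of $R_j$ is called a \emph{lift} of its restriction to the real axis. It is \emph{small} if it has the form
$$
\sigma=\sigma_1+\dots+\sigma_j,\qquad\sigma_i\in R_i,\quad\sigma_i=O^\infty(e^{-\delta\re Z_i}).
$$
It is \emph{good} if it has the form $c\m(1+\sigma)$ with $\sigma$ small. We extend $Z_1$ as $t$, and $Z_j$ by a good lift in $R_{j-1}$, whose existence is part of Lemma \ref{lifts}. This extends the monomials of level at most $j$. Then $R_j$ consists of the functions $F$ such that:
\begin{itemize}
\item[(i)] the restriction of $F$ to the real axis belongs to $K_j$;
\item[(ii)] for every $N$ we have $F=\sum_\alpha F_\alpha e^{-\alpha Z_j}+O^\infty(e^{-N\re Z_j})$, where the sum is finite, $\alpha\in\R$ and $F_\alpha\in R_{j-1}$;
\item[(iii)] $\bar\partial F=O^\infty(e^{-\delta|\g^+|})$ if $\g^+$ exists and has level at most $j$, and $\bar\partial F=0$ otherwise.
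\end{itemize}
Condition (iii) is omitted on the half-line. At each level the induction will give $\re Z_j\ge r$. So small lifts, and $\bar\partial$ of all lifts, are $O^\infty(e^{-\delta r})$. This is all that the next lemma uses about them.

\begin{lemma}\label{scales}
Suppose that $Z_2,\dots,Z_j$ have been extended by good lifts. Let $2\le i\le j$, and let $\m$ be a large monomial of level $m\le j$.
\begin{itemize}
\item[(a)] On the half-line, $Z_i'\sim|Z_i|\rho_{\z_i}$, $Z_{i-1}'\prec Z_i'$ and $\rho_\m\asymp|Z_m'|$, and (\ref{rate}) holds. On $D$ we have $Z_i=O^\infty(|Z_i|^{1+\epsilon})$ for every $\epsilon>0$.
\item[(b)] If $\m\preceq\g^2$, then $|\m(r+iv)|\asymp|\m(r)|$ on $D_\g$.
\item[(c)] Let $G=c\m(1+\sigma)$ be a good lift with $c>0$ and $\m\preceq\g$, and let $\im G$ be bounded on the real axis. Then on $D_\g$
\begin{equation}\label{angle}
\arg G(r+iv)=v\rho_\m(r)+o\bigl(1/(r^2\rho_\m(r))\bigr).
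\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
We prove (a) and (b) by induction on the level, together with the estimate $\nabla Z_i=O(|Z_i'(r)|)$ on $D_\g$. If $p<i$ is the level of $\z_i$, then
\begin{equation}\label{logZ}
\log Z_i=\mathrm{const}+\sum_{l\le p}c_lZ_l+O^\infty(e^{-\delta r}),\qquad c_p>0 .
\end{equation}
On the half-line its derivative is equivalent to $c_p|Z_p'|\sim\rho_{\z_i}$. Also $\rho_{\z_{i-1}}<\rho_{\z_i}$ for $i\geq3$, since $\z_i/\z_{i-1}$ is large. This gives the first three assertions of (a). All derivatives of (\ref{logZ}) are $O(|Z_p|^2)=O(\log^2|Z_i|)$, which gives the last assertion. Then (\ref{rate}) follows, since $\rho_\m=O(|Z_m|^2)$ and $r\preceq Z_m\asymp\log|\m|$.

If the gradient estimate is known up to level $m$, then $\nabla\log\m=O(\rho_\m)=O(\rho)$ for $\m\preceq\g^2$. As $v=O(1/\rho)$, this proves (b). Applying it to $\z_{m+1}$ and using (\ref{logZ}), we obtain the gradient estimate for $Z_{m+1}$.

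For (c), note that $\arg G(r)=O(1/|G|)$ is negligible by (\ref{rate}), and that $v=O(1/\rho_\m)$. The factor $1+\sigma$ changes the argument between $r$ and $r+iv$ by $O(|v|e^{-\delta r})$. So it suffices to prove, for each scale $Z$ of index between $2$ and $m$, that
\begin{equation}\label{taylor}
\im Z(r+iv)-\im Z(r)=v\re Z'(r)+o(|v|/r^2).
\end{equation}
By (a), $v=O(1/|Z|)$ and $|Z|\ge e^{\delta r}$. By Taylor's formula the error in (\ref{taylor}) is
$$
-\tfrac12v^2\im Z''(r)+O(|v|^3|Z|^{1+\epsilon})+O(|v|e^{-\delta r}),
$$
where the last term comes from $\bar\partial Z$. On the real axis $\im Z$ is bounded and $Z'''=O(|Z|^{1+\epsilon})$. A second difference with step $|Z|^{-1/3}$ therefore gives $\im Z''(r)=O(|Z|^{2/3+\epsilon})$. This proves (\ref{taylor}).
\end{proof}

Suppose that in (c) the monomial $\m$ belongs to $\mathcal E\cup\{\z_2,\dots,\z_n\}$. By the choice of $\theta$ we have $|v|\le\pi/(2(\rho_\m+r^{-2}))$, except when $\m=\g\succ\z_n$ and $v>0$. Apart from this exception, (\ref{angle}) and (\ref{rate}) give
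\begin{equation}\label{inside}
\frac\pi2-|\arg G|\ge\frac\delta{r^2\rho_\m},\qquad\text{hence}\quad\re G\ge|G|^{1-\gamma}\ \text{ for every }\gamma>0 .
\end{equation}
In the exceptional case $-o(1)\le\arg G\le2\pi/3+o(1)$. In both cases $G$ lies, for large $r$, inside the domain of any given lateral function.

\begin{lemma}\label{lifts}
Let $1\le j\le n$. If $j\ge2$, then $Z_j$ has a good lift in $R_{j-1}$, and on $D$
\begin{equation}\label{dom}
\re Z_j\ge|Z_j|^{1-\gamma}\ \text{ for every }\gamma>0,\qquad\re Z_{j-1}=o(\re Z_j).
\end{equation}
The set $R_j$ is a ring, and every $f\in K_j$ has a lift in $R_j$. The lift can be chosen small if $f\to0$, and good if $f\sim c\m$ with $\m$ of level at most $j$.
\end{lemma}

\begin{proof}
We use induction on $j$. It provides the good lift of $Z_j\in K_{j-1}$.

\emph{Step 1: the inequalities (\ref{dom}).} They are obvious on the half-line. On $D_\g$ the first is (\ref{inside}), and it implies the second if $j=2$. For $j\ge3$ put $\q=\z_j/\z_{j-1}$. If $\q^2\succeq\z_j$, then $|Z_{j-1}|=O(|Z_j|^{1/2})$, and we are done. Otherwise $\rho_{\z_{j-1}}\asymp\rho_{\z_j}$, and (\ref{angle}) gives $\arg Z_j-\arg Z_{j-1}=O(\rho_\q/\rho_{\z_j})$. With (\ref{inside}) this yields
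$$
\frac{\re Z_{j-1}}{\re Z_j}=O\Bigl(\frac{r^2\rho_\q}{|\q|}\Bigr)\to0 .
$$

It follows that large monomials of level at most $j$ tend to infinity on $D$. The elements of $R_{j-1}$ are $O^\infty(e^{\epsilon\re Z_j})$ for all $\epsilon>0$, and those of $R_j$ are $O^\infty(e^{C\re Z_j})$. Moreover $|Z_j|=o(|\g^+|)$ when $\g^+$ has level at most $j$, so the bound in (iii) absorbs factors $e^{C\re Z_j}$. Hence $R_j$ is a ring containing $R_{j-1}$ and the $e^{cZ_j}$.

\emph{Step 2: improving a lift.} Let $f\to0$ have a lift $F$, and take (ii) with $N=1$. By Theorem \ref{tower} for $K_{j-1}$, a nonzero element of $K_{j-1}$ has modulus $e^{o(\re Z_j)}$. Thus, on the real axis, $F_\alpha=0$ for $\alpha<0$ and $F_0\to0$. Subtract from $F$ the terms with $\alpha<0$, and replace $F_0$ by a small lift of its restriction. This does not change $F$ on the real axis, and the result is a small lift of $f$. If $f\sim c\m$ has a lift, applying this to $f/(c\m)-1$ gives a good lift.

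\emph{Step 3: the operations.} It remains to show that the germs having a lift are closed under (A), (D) and (L). By Step 2 we may use small lifts for $s_i$ and $s$, and a good lift for $E$. We claim that the composite function on $D$ then belongs to $R_j$, provided that in (L) we use $h$ when $\e\preceq\g$ and $h^\sharp$ when $\e\succ\g$. On the half-line we always use $h$. This claim is included in the induction.

The composite is defined. In (D) this follows from (\ref{dom}), and in (L) with $\e\preceq\g$ from the discussion of (\ref{inside}). The function $h^\sharp$ is evaluated at the point with logarithm $\log c+\log\e+\log(1+\sigma)$. Property (i) holds because $h^\sharp=h$ near $\arg z=0$. Property (iii) follows from the chain rule: $h^\sharp$ is used only when $\e\succeq\g^+$, and it contributes $O^\infty(e^{-\delta|\e|})$.

To prove (ii), first consider (A), or (D) with $m<j$, or (L) with $\e$ of level less than $j$. Deleting the component $\sigma_j$ of each small lift writes each argument as
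$$
U+U^*,\qquad U\in R_{j-1},\quad U^*\in R_j,\quad U^*=O^\infty(e^{-\delta\re Z_j}).
$$
Here $U$ is an argument of the same type at level $j-1$. In particular, in (L) its imaginary part is still bounded on the real axis. Expand in powers of $U^*$. The coefficients are derivatives of $A$, $\phi$, $h$ or $h^\sharp$ at $U$, and lie in $R_{j-1}$ by induction. The remainder of order $p$ is $O^\infty(e^{-p\delta\re Z_j/2})$. For $h^\sharp$ there are also antiholomorphic terms, which are $O^\infty(e^{-\delta|\e|})$. They are $O^\infty(e^{-N\re Z_j})$ for every $N$, because $\e\succ\g\succeq\z_j$. This gives (ii).

In the remaining cases $\re\zeta\asymp\re Z_j$, or $\log|E|\asymp\re Z_j$. Replace $\phi$, $h$ or $h^\sharp$ by a long enough partial sum of its expansion. The error is $O^\infty(e^{-N\re Z_j})$. The terms $P_\alpha(\zeta)e^{-\alpha\zeta}$ and $E^{-p/k}$ belong to $R_j$ by the case (A). So (ii) holds again.
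\end{proof}

\subsection{Proof of Theorem \ref{tower}}

Let $f\in K_n$, and apply (ii) on the half-line. Suppose that for some $N$ there is a nonzero coefficient $f_\alpha$ with $\alpha<N$. For the least such $\alpha$ we get $f\sim f_\alpha e^{-\alpha Z_n}$, and we conclude by induction. Otherwise
\begin{equation}\label{flat}
f=O(e^{-N\re Z_n})\quad\text{for every }N,
\end{equation}
and we must show that $f=0$.

The strips $D_\g$ satisfy (\ref{strip}). Indeed, $\rho$ is constant if $\g$ has level $1$, and otherwise $\rho\ge e^{\delta r}$ and $\rho'=O(\rho^{1+\epsilon})$ by Lemma \ref{scales}(a). The function $(\log\omega)'$ is the harmonic mean of $\pi/(2a)$ and $\pi/(2b)$. So it is comparable to $\rho$ and at most $\rho+r^{-2}$, and
$$
\omega\asymp|Z_n|\ \text{ if }\g=\z_n,\qquad\omega=O(|\g|e^{-\theta r/2})\ \text{ if }\g\succ\z_n .
$$

Call a gauge $\g$ \emph{reached} if $\g=\z_n$, or if $\g\succ\z_n$ and $f=O(e^{-\delta|\g|})$ for some $\delta>0$. For such a gauge, $f=O(e^{-N\omega})$ for every $N$; when $\g=\z_n$ this is (\ref{flat}). Let $F$ be a lift of $fe^{-CZ_n}$ to $D_\g$, where $C$ is so large that $F=O^\infty(1)$. If $\g^+$ does not exist, then $F$ is holomorphic, and $f=0$ by Lemma \ref{PL}. Since $\mathcal E$ is finite, it is enough to prove that $\g^+$ is reached whenever $\g$ is. We use two steps.

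\emph{First step: $\n=\min(\g^+,\g^2)$ is reached.} By Lemma \ref{scales}(b), we have $|\g^+(r+iv)|\ge\delta|\n(r)|$ on $D_\g$. Apply Lemma \ref{PL} with $\nu=\delta|\n(r)|$. The quotient $\nu/\omega$ increases because $\rho_\n\ge\rho+\delta$. Since $\rho_\n\le2\rho=O((\log\omega)')$, we have $|\n(\tilde r)|\asymp|\n(r)|$. As $\n\succ Z_n$, we obtain $f=O(e^{-\delta|\n|})$.

\emph{Second step: if $\g\succeq\z_n^2$ and the level $m$ of $\g^+$ exceeds that of $\g$, then $e^{cZ_m}$ is reached for small $c>0$.} Here $\rho\ge2\rho_{\z_m}$, so (\ref{angle}) gives $|\arg Z_m|\le\pi/3+o(1)$ on $D_\g$. Hence
$$
\log|\g^+(r+iv)|\ge\delta\re Z_m(r+iv)\ge\delta'\re Z_m(r).
$$
Lemma \ref{PL} therefore applies with $\nu=\delta|e^{\delta'Z_m(r)}|$. Since $\z_m\preceq\g$, we have $Z_m(\tilde r)\asymp Z_m(r)$, and the assertion follows.

If $\g$ and $\g^+$ have the same level, finitely many applications of the first step lead from $\g$ to $\g^+$. Otherwise we apply the first step and then the second. This gives a reached gauge below $\g^+$ and of the same level as $\g^+$, and we are in the previous case. Theorem \ref{tower} is proved. \qed

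\subsection{Enlarging a tower}

By Theorem \ref{tower} and (A), the ring $K=K_n$ is a field. It is closed under $d/dt$, by the chain rule and the condition $Z_j\in K_{j-1}$. By an \emph{extension} of $K$ we mean the field of another tower which contains $K$ after $t$ has been replaced by $e^t$ finitely many times.

\begin{proposition}\label{extend}
Let $f\in K$ be nonzero. Each of the following germs belongs to an extension of $K$:
\begin{itemize}
\item[(a)] $\log f$, and $\phi(-\log f)$ if $\phi$ is a Dulac function, $f>0$ and $f\to0$;
\item[(b)] $h(f)$, if $h$ is a lateral function, $\re f\to+\infty$ and $\im f$ is bounded;
\item[(c)] $e^f$, if $\im f\to0$.
\end{itemize}
\end{proposition}

\begin{proof}
The scales $t,Z_1(e^t),\dots,Z_n(e^t)$, with the same set $\mathcal E$ composed with $e^t$, form a tower which extends the given one. In it the old monomials involve only scales of index at least $2$. Write $f=c\m(1+s)$ with $s\to0$. Then $\log f$ belongs to the new field, and under the hypothesis of (a) the germ $-\log f$ has the form required in (D). For (b), add $\m$ to $\mathcal E$.

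We prove (c) in the original tower. No monomial is comparable to $Z_1$. If $f\asymp Z_j$ with $j\geq2$, then $f/Z_j$ has a real limit, and we subtract the corresponding multiple of $Z_j$. Repeating this, we obtain $f=\sum c_jZ_j+g$, where $g\in K$, $\im g\to0$, and $g$ is comparable to no scale. If $g$ is bounded, then $e^f\in K$ by (A).

Otherwise $Z_j\prec g\prec Z_{j+1}$ for some $j$, the second condition being omitted if $j=n$. By Lemma \ref{lifts} on the half-line, $g=c\m(1+\sigma_1+\dots+\sigma_n)$, and $\m$ has level at most $j$. Put
$$
Z=\pm c\m(1+\sigma_1+\dots+\sigma_j)\in K_j ,
$$
with the sign chosen so that $\re Z\to+\infty$. Then $g\mp Z\to0$, so $\im Z\to0$. Insert $Z$ after $Z_j$. The old operations are instances of the new ones, so we obtain a tower whose field contains $K$ and $e^{\pm Z}$. By (A) it contains $e^f$.
\end{proof}

\subsection{The passages}

\begin{proposition}\label{passage}
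Let $Q$ be a passage as in Section \ref{ends}, and let $x\in K$ be a positive germ tending to $0$. Then any finite number of the germs $Q_I^{(p)}(x)$ belong to an extension of $K$.
\end{proposition}

Extensions are differential fields and $x'\ne0$, so it suffices to treat $p=0$.

\medskip\noindent\textbf{Regular passages.} In a flow box along $\Gamma$, the divisor $\mathcal D$ is empty or coincides with the leaf. By (\ref{pert}) and the variational equations, the $Q_I$ are meromorphic at $x=0$. So $Q_I(x)\in K$.

\medskip\noindent\textbf{Saddles.} Straighten the separatrices and linearize the equation to first order along them. We obtain coordinates on a neighborhood of $|x|,|y|\le2$ in which the passage goes from $y=1$ to $x=1$, and $\mathcal D\subset\{xy=0\}$. By (\ref{pert}), after increasing $m$, the leaves satisfy
$$
x\frac{dy}{dx}=-y\Bigl(a+\Theta\bigl(x,y,\lambda/(xy)^m\bigr)\Bigr),\qquad a>0,
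$$
where $\Theta$ is holomorphic and $\Theta(x,y,0)$ is divisible by $xy$. We show that $Q_I(e^{-\zeta})$ is a Dulac function. Proposition \ref{extend}(a) then applies.

For $\zeta\in\Omega_\gamma$ and $s$ on the segment $[0,\zeta]$, put $x=e^{s-\zeta}$, $y_0=e^{-as}$ and $y=y_0e^{-w}$. Then $dw/ds=\Theta$, $w(0)=0$, and $Q=e^{-a\zeta-w(\zeta)}$. On the segment we have $|x|,|y_0|\le1$ and
$$
e^{-(1+a)\re\zeta}\le|xy_0|\le e^{-2\delta\re\zeta},\qquad2\delta=\min(1,a).
$$
Set $\lambda=e^{-L\zeta}\kappa$, with $L=m(1+a)+1$ and complex $\kappa$, $|\kappa|\le1$. For $|w|\le1/2$, both $\Theta$ and $\partial_w\Theta$ are $O(e^{-2\delta\re\zeta})$. If $\gamma$ is small, the Picard iterates are thus $O(e^{-\delta\re\zeta})$, and the $p$th one approximates $w$ within $O(e^{-p\delta\re\zeta})$.

Let $\mathcal A$ be the ring of finite sums of terms
$$
e^{\alpha\zeta}P(s,\zeta,\kappa)\,x^iy_0^j\,B(x,y_0),\qquad\alpha\in\R,\quad i,j\in\mathbb Z,
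$$
where $P$ is a polynomial and $B$ is holomorphic near the closed unit bidisc. We claim that, for every $N$, each iterate lies in $\mathcal A$ modulo $O(e^{-N\re\zeta})$. Substitution in $\Theta$ preserves this property, by Taylor's formula in $w$ and in the last argument.

To integrate, discard from $B$ a multiple of a high power of $xy_0$. There remain finitely many series in the $x^iy_0^j$, in each of which one of the two exponents is fixed. In such a series the nonzero numbers $i-aj$ are bounded away from zero. Since $x^iy_0^j=e^{-i\zeta}e^{(i-aj)s}$, termwise integration in $s$ gives an element of $\mathcal A$. Its value at $s=0$ involves only $\zeta$, $\kappa$, exponentials of $\zeta$ and convergent series in $e^{-\zeta}$. This proves the claim.

At $s=\zeta$ we have $x=1$ and $y_0=e^{-a\zeta}$. Hence $Q$ is a Dulac function of $\zeta$, uniformly in $\kappa$. Cauchy's formula in $\kappa$ shows that $e^{-L|I|\zeta}Q_I(e^{-\zeta})$ is a Dulac function, as required.

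\medskip\noindent\textbf{Saddle-nodes.} By Dulac's preliminary normal form \cite{MR}, there are real analytic coordinates in which the unperturbed leaves satisfy
$$
\frac{dy}{dz}=y+xB(x,y),\qquad z=x^{-k},
$$
with $B$ holomorphic for small $x$ and $|y|\le3$. We may assume that the hyperbolic sector lies in $x>0$, above the center manifold.

Fix a large $z_0$ and let $\Sigma=\{\re z\ge z_0,\ |\im z|\le10\}$. The center manifold is the unique solution $y=c(z)$ tending to $0$. It is holomorphic on $\Sigma$, being the fixed point of the contraction $c\mapsto-\int_z^\infty e^{z-z'}xB(x,c)\,dz'$. The function $\eta=y-c(z)$ satisfies $d\eta/dz=(1+O(x))\eta$. The divisor $\mathcal D$ is contained in $\{x=0\}$, together with $\{\eta=0\}$ if the latter is an analytic curve. Let $Q$ be the passage from $y=1$ to $z=z_0$, with exit coordinate $\eta$. We must treat both $Q$ and its inverse.

For large $z_1\in\Sigma$, the solution through $(z_1,1)$ is holomorphic on the rectangle $\Sigma\cap\{\re z\le\re z_1+1/2\}$. It satisfies $e^{-2\re z_1}\le|\eta|\le2$ there, and
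\begin{equation}\label{exit}
Q_0=e^{-z_1(1+o(1))}.
\end{equation}
By (\ref{pert}) the perturbation of the equation is $O(|\lambda|/|x\eta|^m)$, for some $m$, as long as this quantity is small. By Gronwall's inequality the solution persists on the same rectangle for complex $|\lambda|\le e^{-L\re z_1}$, if $L$ is large. So, as functions of $z$, the $Q_I$ are holomorphic far out in $\Sigma$ and are $O(e^{L|I|\re z})$.

Let $T(x,\lambda)=\sum T_I(x)\lambda^I$ be the holonomy along $y=e^{i\varphi}$, $0\le\varphi\le2\pi$. The $T_I$ are meromorphic at $x=0$. Since $dz/d\varphi=i+O(x)$, the germ $T_0$ is holomorphic and acts as $z\mapsto z+2\pi i+O(x)$. For $-9\le\im z_1\le2$ the holonomy path stays in the rectangle above, so its endpoints lie on the graph of one solution. Therefore
\begin{equation}\label{inv}
Q(T(x,\lambda),\lambda)=Q(x,\lambda).
\end{equation}

We now solve $\Psi(T(x,\lambda),\lambda)=\Psi(x,\lambda)+2\pi i$ by a formal series $\Psi=\sum\Psi_I\lambda^I$. With $\Delta$ defined by $T_0$, the equations are $\Delta\Psi_0=2\pi i$ and $\Delta\Psi_I=H_I$. Here $H_I$ is a polynomial, with meromorphic coefficients, in the $\Psi_J^{(p)}\circ T_0$ with $|J|<|I|$. Lemma \ref{abel} gives solutions $\Psi_I\in\mathcal C[\log z]$, and we use their components on the petal $P_0$. In particular
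$$
\Psi_0=z+\sum_{0<p<k}b_pz^{p/k}+b\log z+O(x).
$$
The numbers $b_p,b$ are real, because complex conjugation turns $T_0$ into $T_0^{-1}$ and the formal solution without constant term is unique. Thus $d\Psi_0/dz\to1$ and $\im\Psi_0=\im z+o(1)$ on $\Sigma$.

Consider the formal series $Q(\Psi^{-1}(w,\lambda),\lambda)$. Its coefficients are holomorphic on a half-strip $|\im w|\le9$, have at most exponential growth, and are $2\pi i$-periodic by (\ref{inv}). So they are meromorphic functions of $e^{-w}$ at the origin. This gives the formal identity
\begin{equation}\label{factor}
Q(x,\lambda)=\sum_Ig_I\bigl(e^{-\Psi(x,\lambda)}\bigr)\lambda^I,\qquad g_I\text{ meromorphic at }0 .
\end{equation}
By (\ref{exit}), $g_0$ has a simple zero at $0$. Since $Q_0>0$ and $\im\Psi_0\to0$ on the real axis, $g_0'(0)>0$.

Let $x\in K$ be as in the proposition. Then $z=x^{-k}\in K$ is real. By Proposition \ref{extend}, a suitable extension contains any finite number of the $\Psi_J(x)$, as well as $e^{-\Psi_0(x)}$. By (\ref{factor}) it contains the required $Q_I(x)$.

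For the inverse passage let $\eta\in K$ be positive and tend to $0$, and put $x=Q_0^{-1}(\eta)$. The Taylor coefficients of the inverse are rational in $x$ and the $Q_I^{(p)}(x)$. So it is enough to show that $x$ lies in an extension. The germ $w=\Psi_0(x)=-\log g_0^{-1}(\eta)$ does, and $\im w\to0$.

Define $E$ by $E+b\log E=w$. By the implicit function theorem, $E/w$ is a convergent series in $1/w$ and $(\log w)/w$. So $E$ lies in an extension, and $\im E$ is bounded. On the other hand, write $\Psi_0=z(1+h)+b\log z$, where $h\in\mathcal C$ is $O(x)$. By the same theorem, $E/z$ is a convergent series in $1/z$ and $h$, equal to $1+O(x)$. Inverting the map $z\mapsto E$ in $\mathcal C$, we see that $z$ is a lateral function of $E$. By Proposition \ref{extend}(b), $z$ lies in an extension, and so does $x=z^{-1/k}$. Proposition \ref{passage} is proved. \qed

\subsection{Proof of Theorems \ref{nonosc} and \ref{main}}

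Take the half-transversal of Section \ref{ends}, with coordinate $u$, and start from $u=e^{-t}\in K_1$. By the chain rule, $d_I(u)$ is a polynomial in $u$ and in finitely many germs $Q_J^{(p)}(x)$. Here $Q$ runs over the passages, and $x$ is the point at which the unperturbed orbit enters $Q$. Apply Proposition \ref{passage} to the passages in their order. We obtain a tower whose field contains $u$ and any prescribed finite set of the $d_I(u)$. This field is closed under $d/du$, and its nonzero elements have no zeros near $t=+\infty$ by Theorem \ref{tower}. This proves Theorem \ref{nonosc}.

Now let $M_1,\dots,M_p$ be a basis of the space $V$ of Section \ref{bautin}, written on the cross-section just used. The $M_i$ are finite linear combinations of the $d_I$. The Wronskians of $M_1,\dots,M_j$, for $1\le j\le p$, are not identically zero. By Theorem \ref{nonosc} they have no zeros on some interval $(0,u_1)$. By the usual derivation-division argument, every nonzero element of $V$ has at most $p-1$ zeros there, counted with multiplicity. The same holds at the other end of $\Pi$.

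On the remaining compact interval the number of zeros is uniformly bounded, by Hurwitz's theorem and the compactness of the unit sphere of $V$. Hence $\sup_\xi\mathcal Z(M_\xi)<\infty$. By Proposition \ref{select} this supremum bounds $\Cycl(\Pi,X_\lambda)$.

Restriction to an arc cannot increase the cyclicity. So if $\Cycl(\Pi,X_\lambda)=0$, any arc satisfies (\ref{arc}). Otherwise we apply Proposition \ref{select} with $N=\Cycl(\Pi,X_\lambda)$. Theorem \ref{main} is proved. \qed

\section{Concluding remarks}\label{remarks}

By Poincar\'e compactification, Theorem \ref{main} applies to every period annulus of a polynomial vector field, bounded or not, under deformations of bounded degree. The case $\lambda=0$ of Proposition \ref{passage} does not use the assumption that the orbits are closed. It places the return map of any polycycle with elementary vertices in a tower, and so recovers the non-accumulation of limit cycles on such a polycycle \cite{E,I}.

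The method also applies to the period function. The following statement was proved for bounded annuli by Chicone and Dumortier \cite{CD}; for hyperbolic polycycles see \cite{MS}.

\begin{proposition}
On any period annulus of a planar polynomial vector field, the period function is constant or has finitely many critical points.
\end{proposition}

\begin{proof}
Compactify and blow up as in Section \ref{ends}. The time form along the leaves is meromorphic, with poles on $\mathcal D$. The time $\tau(x)$ spent in a regular passage is meromorphic in $x$. At a saddle it is the integral over $[0,\zeta]$ of a function approximable to every order in $\mathcal A$, so it is a Dulac function of $\zeta$.

At a saddle-node, $\tau$ is holomorphic and of exponential growth far out in $\Sigma$. Up to sign, $\Delta\tau$ is the time along the holonomy path, which is meromorphic in $x$. By Lemma \ref{abel} and the argument giving (\ref{factor}), $\tau$ is the sum of an element of $\mathcal C[\log z]$ and a meromorphic function of $e^{-\Psi_0}$.

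Near each end of the annulus, the period and its derivative thus belong to the field of a tower. The claim follows from Theorem \ref{tower}.
\end{proof}

Our argument gives no explicit bound, and no bound uniform in $X_0$. Nor does it count the limit cycles which tend to the boundary of $\Pi$, since these need not be detected by Melnikov functions. The finite cyclicity of \emph{closed} period annuli in arbitrary analytic families, and Roussarie's conjecture in full, are not proved here.

\end{document}
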